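# Nonlinear validity of Whitham's modulation equations for stable periodic waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Whitham's modulation equations describe true solutions of the generalized Whitham equation $u_t+\partial_x(f(u)+m(D)u)=0$. The periodic waves may have any amplitude and their parameters may vary by order one. The approximation holds for as long as the modulation stays smooth and the waves stay spectrally stable in the strong sense of Krein. Integrability, gauge symmetry and analyticity are not assumed. Conversely, the conclusion forces spectral stability. The hypothesis holds for all cnoidal waves of KdV, and for the small Benjamin–Feir stable waves of the generalized KdV, Whitham and intermediate long wave equations.

## 1. Introduction

### 1.1 The problem and previous results

Consider
$$u_t+\partial_x\big(f(u)+m(D)u\big)=0,\qquad x\in\mathbb R,\quad D=-i\partial_x. \tag{1}$$
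Whitham [W] predicted in 1965 that a periodic wave whose parameters vary on the scale $1/\varepsilon$ keeps this form for times of order $1/\varepsilon$, with parameters governed by a first-order system. For (1) this system was derived formally in [BHIS]. The following is known about the prediction.

* **Spectral and linear results.** The characteristic speeds of the system give the slopes at the origin of the spectral curves of one fixed wave. See [JZ, BNR], and Clarke, Marangell and Perkins [CMP] for (1). The linearized flow about one fixed wave of generalized KdV is described in [R, ARS].
* **Equations with a gauge symmetry.** Nonlinear validity is known for plane waves of Schrödinger and complex Klein–Gordon equations, which become constant states in polar coordinates. See [DS, BKS, HLS] for analytic data and [Gr, BKZ, ST] for Sobolev data. The paper [DKS] treats a model system, and names the absence of this symmetry as the essential obstacle to a general theory.
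* **Integrable equations.** For KdV, inverse scattering yields modulated waves in the small dispersion limit, for certain classes of data [LL, DVZ].
* **Nonlinear stability of one wave.** Bukieda and de Rijk [BdR] recently proved that a fixed KdV cnoidal wave is stable under localized perturbations. Their method needs a conserved functional with semidefinite Hessian, which for KdV comes from the integrable hierarchy.

Whitham-type expansions were also used by Lebeau [Le] to prove instability for supercritical wave equations, and modulated wave trains of dissipative systems are treated in [DSSS].

To my knowledge, nonlinear validity was not known for any non-integrable equation of the form (1). This paper proves it, in the setting of [CMP].

### 1.2 Setting

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, let $\langle\cdot\rangle$ be the mean over $\theta\in\mathbb T$, and put $\Omega(\xi)=\xi m(\xi)$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm, and $\|\cdot\|_s$ for the $H^s$ norm. We assume throughout:

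**(H1)** $f\in C^\infty(\mathbb R)$. The symbol $m$ is real, even and smooth, and $|m^{(l)}(\xi)|\le C_l(1+|\xi|)^{\alpha-l}$ for some $\alpha\ge0$ and all $l$.

**(H2)** There is an open set $\mathcal U$ of parameters $p=(k,M,P)$, with $k>0$, and there are smooth real functions $c(p)$ and $\phi(\theta;p)$. The function $\phi(k(x-ct);p)$ is a nonconstant solution of (1), with $\langle\phi\rangle=M$ and $\langle\phi^2/2\rangle=P$.

**(H3)** For a fixed sign $\varsigma$, we have $\varsigma\,(c-f'(\phi)-m(\xi))\gtrsim|\xi|^\alpha$ for large $|\xi|$, uniformly in $\theta$ and locally uniformly in $p$.

Condition (H3) is automatic for generalized KdV, where $m=-\xi^2$.

With $g'(u)=uf'(u)$, **Whitham's system** is
$$p_T+F(p)_X=0,\qquad F=\Big(kc,\ \ \langle f(\phi)\rangle+m(0)M,\ \ \big\langle g(\phi)+\tfrac12\phi\,\Omega'(kD_\theta)\phi\big\rangle\Big). \tag{2}$$

In the frame of the wave, the linearization of (1) is $v_t=Av$, where
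$$A=\partial_xL,\qquad L=c-f'(\phi(kx;p))-m(D).$$
For an operator $\mathsf P$ of period $2\pi/k$, the Bloch fibre $\mathsf P_\tau$ acts on functions on $\mathbb T$ by $\mathsf P(e^{ik\tau x}v(kx))=e^{ik\tau x}(\mathsf P_\tau v)(kx)$. We usually suppress the dependence on $p$. A Hermitian form $H$ is *conserved* if $HA_\tau+A_\tau^*H=0$.

**Definition.** The wave $p$ is **strongly stable** if the following two conditions hold.

**(S1)** The eigenvalue $0$ of $A_0$ has algebraic multiplicity three, and $F'(p)$ has three distinct real eigenvalues.

**(S2)** For $|\tau|\le\frac12$, each eigenvalue $\lambda$ of $A_\tau$ with $(\lambda,\tau)\ne(0,0)$ satisfies (a) or (b):

* (a) $\lambda$ is purely imaginary and algebraically simple.
* (b) The energy $L_\tau$ is definite on the generalized eigenspace of $\lambda$. More generally, $L_\tau$ may be replaced by any family of conserved forms on a Sobolev space that is defined and smooth near $(p,\tau)$.

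The multiplicity condition follows from the assumption $\ker L_0=\operatorname{span}\phi'$ made in [CMP] (see Proposition 4.1 there). Condition (S2) is spectral stability with Krein's classical proviso that colliding eigenvalues have the same signature.

### 1.3 Results

Fix any $T_*>0$. Let $\mathcal D$ be the space of smooth real functions on $\mathbb T\times\mathbb R\times[0,T_*]$ that lie in $L^\infty_TL^2_{\theta,X}$ together with all their derivatives.

A **modulation** is a smooth solution $p(X,T)$ of (2) on $\mathbb R\times[0,T_*]$, with values in a compact set $\mathcal K\subset\mathcal U$ and with $p_X\in\mathcal D^3$. It need not be small, and it may have different limits as $X\to\pm\infty$. Choose $\psi$ with $\psi_X=k$ and $\psi_T=-kc$.

When (S1) holds on $\mathcal K$, Section 3 constructs correctors $U_1,U_2,\psi_1,\psi_2\in\mathcal D$ by solving linear equations. The $\psi_l$ are independent of $\theta$ and vanish at $T=0$. Put
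$$U=\phi(\theta;p)+\varepsilon U_1+\varepsilon^2U_2,\qquad \Psi=\psi+\varepsilon\psi_1+\varepsilon^2\psi_2,$$
and, for a phase shift $\sigma(x,t)$,
$$u^\sigma(x,t)=U\big(\varepsilon^{-1}\Psi(\varepsilon x,\varepsilon t)+\sigma(x,t),\,\varepsilon x,\,\varepsilon t\big).$$
The initial wave train is
$$u_{\rm in}(x)=\big(\phi+\varepsilon U_1\big)\big|_{\theta=\psi(\varepsilon x,0)/\varepsilon,\ X=\varepsilon x,\ T=0}.$$
Finally, fix an integer $j\ge0$ such that $s:=\frac\alpha2+j(\alpha+1)>\frac32$.

**Theorem 1 (validity).** *Let $p$ be a modulation such that every wave in $\mathcal K$ is strongly stable. There are $\varepsilon_0,\delta_0,C>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and let $u_0\in u_{\rm in}+H^\infty$ be real with*
$$\delta:=\|u_0-u_{\rm in}\|_s\le\delta_0\varepsilon .$$
*Then the solution $u$ of (1) with data $u_0$ exists and is smooth on $[0,T_*/\varepsilon]$. There is a function $\sigma$ with $\sigma(\cdot,0)=0$ such that, on this whole interval,*
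$$\|u-u^\sigma\|_s+\|\sigma_x\|+\|\sigma_t\|\le C(\delta+\varepsilon^{3/2}). \tag{3}$$
*In particular, with $(X,T)=(\varepsilon x,\varepsilon t)$,*
$$\sup_{x\in\mathbb R,\ 0\le t\le T_*/\varepsilon}\Big|u(x,t)-\phi\Big(\frac{\psi(X,T)}\varepsilon+\psi_1(X,T);\,p(X,T)\Big)\Big|\le C\big(\varepsilon+\delta\varepsilon^{-1/2}\big). \tag{4}$$

For $u_0=u_{\rm in}$ the error in (4) is $O(\varepsilon)$. For all the data allowed, (4) shows that $u(X/\varepsilon,T/\varepsilon)\rightharpoonup M$ and $\frac12u^2(X/\varepsilon,T/\varepsilon)\rightharpoonup P$ as $\varepsilon\to0$. Thus (2) governs the small dispersion limit.

Taking $p$ constant gives a stability statement for a single wave of a non-integrable equation. A localized perturbation of size $\delta$ stays of size $\delta$, modulo a phase modulation, for times of order $1/\delta$.

**Theorem 2 (stability is necessary).** *Let $p$ be a modulation such that (S1) holds on $\mathcal K$. If the conclusion of Theorem 1 holds, then each wave $p(X_0,0)$ is spectrally stable: all eigenvalues of all the $A_\tau$ are purely imaginary.*

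**Theorem 3 (examples).**

*(i) Every cnoidal wave of the KdV equation is strongly stable.*

*(ii) Assume (H1) and $\Omega''\neq0$ on $(0,\infty)$. If $\alpha>0$, assume also $|m(\xi)|\gtrsim|\xi|^\alpha$ for large $\xi$. Put*
$$I(k,M)=\Omega''(k)\Big[f'''(M)+f''(M)^2\Big(\frac1{m(k)-m(2k)}+\frac2{\Omega'(k)-m(0)}\Big)\Big].$$
*If $I(k_0,M_0)>0$, then the waves of small nonzero amplitude with $(k,M)$ near $(k_0,M_0)$ satisfy (H2) and (H3) and are strongly stable.*

Part (ii) applies to generalized KdV, where $I>0$ means $f''^2>3k^2f'''$, and to the intermediate long wave equation. It also applies to Whitham's equation, with $f=u^2$ and $m=\sqrt{\tanh\xi/\xi}$. There $I>0$ is the condition of Hur and Johnson [HJ], which numerically is $k<1.146\ldots$

**Limits of the results.** Borderline waves, which are spectrally stable but not strongly stable, are not covered. The data must contain the first corrector $\varepsilon U_1$. The modulation must stay away from zero amplitude and from the solitary wave limit.

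### 1.4 Method

The linearization about a modulated wave has coefficients that oscillate with amplitude of order one. A direct energy estimate therefore loses a factor $e^{C/\varepsilon}$. The Hamiltonian does not prevent this, because its Hessian is indefinite.

We instead correct the Hessian by a smoothing operator, using spectral stability, to get a nonnegative conserved form for each single wave (Section 4). This form degenerates along the translation mode. Adding the perturbation of the wave number as a redundant unknown makes it definite (Section 5). We then quantize it along the phase of the true solution, at a cost $O(\varepsilon)$ per unit time (Sections 6 and 7).

Measuring perturbations modulo a phase, through the gradient of that phase, is an idea from [DSSS, JNRZ, R, BdR].

## 2. The Bloch operators

By (H3), $A_\tau$ is elliptic of order $\alpha+1\ge1$. It is the sum of a bounded operator and a skew-adjoint operator with Hilbert–Schmidt resolvent. We use three standard facts.

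**(B1)** The spectrum is discrete. Riesz projections have finite rank and smooth kernels, and they continue smoothly in $(p,\tau)$.

**(B2)** If all Riesz projections of $v$ vanish, then $v=0$. This is Keldysh's theorem applied to $iA_\tau^*$: a bounded perturbation of a self-adjoint operator with Hilbert–Schmidt resolvent has a complete system of generalized eigenvectors [GK, Theorem V.10.1].

**(B3)** The spectrum is symmetric under $\lambda\mapsto-\bar\lambda$, with multiplicities. For $\tau\notin\mathbb Z$ this follows from $A_\tau^*=-(\partial_\theta+i\tau)^{-1}A_\tau(\partial_\theta+i\tau)$. For $\tau=0$ it follows by continuity.

With $\xi=k\tau$, we have $A_\tau=A_0+i\xi A^{(1)}+(i\xi)^2A^{(2)}+O(\xi^3)$, where
$$A^{(1)}=c-f'(\phi)-\Omega'(kD_\theta),\qquad A^{(2)}=\tfrac i2\Omega''(kD_\theta).$$
Differentiating the profile equation and the normalizations in (H2) gives
$$\begin{gathered}A_0\phi'=0,\qquad A_0\phi_M=-kc_M\phi',\qquad A_0\phi_P=-kc_P\phi',\qquad A_0\phi_k+A^{(1)}\phi'=-kc_k\phi',\\ A_0^*1=A_0^*\phi=0,\qquad \langle\partial_p\phi\cdot q\rangle=q_2,\qquad\langle\phi\,\partial_p\phi\cdot q\rangle=q_3\quad(q\in\mathbb C^3).\end{gathered}\tag{5}$$
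So $\phi',\phi_M,\phi_P$ are independent elements of the generalized kernel of $A_0$.

The next lemma is essentially the main computation of [CMP] and [BNR]. We prove it in the form we need.

**Lemma 4.** *Suppose that $0$ has algebraic multiplicity three at $(p_0,0)$, and let $\Pi$ be the continued Riesz projection. Put*
$$\Phi_1=\Pi(\phi'+i\xi\phi_k),\qquad\Phi_2=\Pi\phi_M,\qquad\Phi_3=\Pi\phi_P.$$
*If $\Pi v=\sum a_l\Phi_l$, put $q(v)=(i\xi a_1,a_2,a_3)$. Then near $(p_0,0)$ there is a smooth matrix $\mathsf N(p,\tau)$ with*
$$q(A_\tau v)=i\xi\,\mathsf N\,q(v),\qquad \mathsf N(p,0)=c-F'(p).$$

*Proof.* Let $e_1=\phi'+i\xi\phi_k$. By (5), $(A_\tau+i\xi kc_k)e_1=O(\xi^2)$. The operator on the left is invertible on $\ker\Pi$, uniformly for small $\xi$. Hence
$$\Phi_1=e_1+O(\xi^2),\qquad A_\tau\Phi_1=-i\xi kc_k\Phi_1+O(\xi^2).$$
Also $A_\tau\Phi_2=-kc_M\Phi_1+O(\xi)$ and $A_\tau\Phi_3=-kc_P\Phi_1+O(\xi)$. Conjugating the matrix of $A_\tau$ by $\operatorname{diag}(i\xi,1,1)$ therefore gives $i\xi\mathsf N$ with $\mathsf N$ smooth. The first row of $\mathsf N(p,0)$ is $-k\partial_pc$, as claimed.

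For the other rows, fix $q\in\mathbb C^3$. For $\xi\ne0$, the element of $\operatorname{ran}\Pi$ with $q(v)=q$ is
$$v=(i\xi)^{-1}q_1\phi'+\partial_p\phi\cdot q+O(\xi).$$
Put $h_2=1$ and $h_3=\phi$. By (5), $\langle h_lv\rangle=q_l+O(\xi)$ for $l=2,3$. Apply this to $(i\xi)^{-1}A_\tau v$, and use $A_0^*h_l=0$ and $\langle h_lA^{(1)}\phi'\rangle=0$. Letting $\xi\to0$ gives
$$(\mathsf N(p,0)q)_l=\langle h_lA^{(1)}\partial_p\phi\cdot q\rangle+q_1\langle h_lA^{(2)}\phi'\rangle .$$
Here $\langle A^{(2)}\phi'\rangle=0$ and $\langle\phi A^{(2)}\phi'\rangle=-\frac12\langle\phi\,D_\theta\Omega''(kD_\theta)\phi\rangle$. Comparing with (2), the right side is $cq_l-\partial_pF_l\cdot q$. ∎

## 3. The approximate solution

This section carries out the classical two-scale expansion [Lu], with remainder bounds.

Let $K$ be the distribution kernel of $m(D)$. By (H1), $K=(1-\partial^2)^NK_0$ for some $N$, with $K_0$ continuous and rapidly decreasing. Integrals against $K$ and $K'$ are understood by moving the derivatives onto the other factor.

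For functions $U(\theta,X,T)$ and $\Psi(X,T)$, define
$$\mathcal MU=\int K(z)\,U\Big(\theta-z\!\int_0^1\!\Psi_X(X-r\varepsilon z,T)\,dr,\ X-\varepsilon z,\ T\Big)dz,$$
$$\mathcal R=(\Psi_T\partial_\theta+\varepsilon\partial_T)U+(\Psi_X\partial_\theta+\varepsilon\partial_X)\big(f(U)+\mathcal MU\big).$$
Let $\operatorname{Res}u$ be the left side of (1). For every *constant* $h$ we have the exact identity
$$\operatorname{Res}u^h=\mathcal R(\Psi/\varepsilon+h,\varepsilon x,\varepsilon t). \tag{6}$$

**Proposition 5.** *If (S1) holds on $\mathcal K$, the correctors can be chosen so that $\varepsilon^{-3}\mathcal R$ is bounded in $\mathcal D$.*

*Proof.* The expression $\mathcal R$ is smooth in $\varepsilon$ down to $\varepsilon=0$, where it equals
$$\mathcal R_0=\Psi_TU_\theta+\Psi_X\partial_\theta\big(f(U)+m(\Psi_XD_\theta)U\big).$$
For all $(U,\Psi)$ we have $\langle\mathcal R_0\rangle=\langle U\mathcal R_0\rangle=0$. So $\mathcal W=\varepsilon^{-1}(\langle\mathcal R\rangle,\langle U\mathcal R\rangle)$ is also smooth at $\varepsilon=0$.

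Write $k$ for $\Psi_X$ in the next formula. Taylor expansion under the integral gives
$$(k\partial_\theta+\varepsilon\partial_X)\mathcal M(ae^{in\theta})=\Big(i\Omega(nk)a+\varepsilon\big[\Omega'(nk)a_X+\tfrac12nk_X\Omega''(nk)a\big]+O(\varepsilon^2)\Big)e^{in\theta}$$
for $a=a(X,T)$. Hence the value of $\mathcal W$ at $\varepsilon=0$ is
$$\mathcal W_0=\partial_T\big(\langle U\rangle,\langle U^2/2\rangle\big)+\partial_X\big(\langle f(U)+m(0)U\rangle,\ \langle g(U)+\tfrac12U\Omega'(\Psi_XD_\theta)U\rangle\big).$$
For any field $p(X,T)$, the choice $U=\phi(\theta;p)$, $\Psi_X=k$ makes $\mathcal W_0$ equal to the last two components of $p_T+F(p)_X$.

Now let $U=\phi+\sum\varepsilon^lU_l$ and $\Psi=\psi+\sum\varepsilon^l\psi_l$ be finite sums with $U_l,\psi_l\in\mathcal D$. Then every $\varepsilon$-derivative of $\mathcal R$ of positive order is bounded in $\mathcal D$. Indeed, each of its terms contains a corrector or a derivative of $p$, possibly differentiated and translated, and Minkowski's inequality handles the integrals in $z$ and $r$. So Taylor's formula in $\varepsilon$ holds in $\mathcal D$, for both $\mathcal R$ and $\mathcal W$.

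Suppose that $\mathcal R$ and $\mathcal W$ are $O(\varepsilon^n)$ in $\mathcal D$. For $n=1$ this holds without correctors, by (H2) and (2). We show how to gain one power of $\varepsilon$.

Write $\mathcal R=\varepsilon^nr+O(\varepsilon^{n+1})$. Since $\varepsilon\mathcal W=O(\varepsilon^{n+1})$, we have $\langle r\rangle=\langle\phi r\rangle=0$. By (S1) and (5), $\Pi r=-\omega\phi'$ for a scalar $\omega(X,T)$, where $\Pi$ is taken at $\tau=0$. Put $V=(A_0+\Pi)^{-1}(1-\Pi)r$. Then $V,\omega\in\mathcal D$ and
$$r-A_0V+\omega\phi'=0.$$

Add $\varepsilon^nU_n$ to $U$ and $\varepsilon^n\psi_n$ to $\Psi$, where
$$U_n=V+\partial_p\phi\cdot q,\qquad\partial_X\psi_n=q_1,\qquad\partial_T\psi_n=\omega-\partial_p(kc)\cdot q,$$
and $q(X,T)\in\mathbb R^3$ is to be chosen. The coefficients of $\varepsilon^n$ in $\mathcal R$ and $\mathcal W$ change by the linearizations of $\mathcal R_0$ and $\mathcal W_0$.

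In $\mathcal R$ the terms with $q$ cancel, because they are tangent to the family of exact waves. The new coefficient is $r-A_0V+\omega\phi'=0$. In $\mathcal W$ the new coefficient is $(q_T+(F'(p)q)_X)_{2,3}+\tilde w$, with $\tilde w\in\mathcal D^2$ independent of $q$. So we solve
$$q_T+(F'(p)q)_X=(\omega_X,-\tilde w),\qquad q|_{T=0}=0.$$
This linear system is uniformly strictly hyperbolic, and its coefficients are bounded with all derivatives. It has a solution in $\mathcal D^3$ on $[0,T_*]$. Its first component shows that $\psi_n=\int_0^T(\omega-\partial_p(kc)\cdot q)\,dT'$ satisfies $\partial_X\psi_n=q_1$.

The steps $n=1$ and $n=2$ prove the proposition. ∎

## 4. A nonnegative conserved form for one wave

In Sections 4–7 every wave in $\mathcal K$ is strongly stable, and constants are uniform for $p$ near $\mathcal K$.

Let $\mathcal P^\mu$ be the class of families $\mathsf P=\operatorname{Op}(a(kx,p,\xi))$, in the left quantization, where $a(\theta,p,\xi)$ is smooth, periodic in $\theta$, and satisfies
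$$|\partial_{\theta,p}^\beta\partial_\xi^la|\le C_{\beta l}(1+|\xi|)^{\mu-l}.$$
Products and adjoints stay in these classes, with the usual orders. Elements of $\mathcal P^{-\infty}$ are called *smoothing*. Put
$$G=\varsigma\,(A^j)^*LA^j\in\mathcal P^{2s},\qquad\zeta=\phi'/\langle\phi'^2\rangle .$$
Since $LA=L\partial_xL$ is skew, $GA+A^*G=0$. By (H3) and Gårding's inequality, there is $\gamma>0$ with
$$(G_\tau v,v)\ge2\gamma\|v\|_s^2-C\|v\|^2. \tag{7}$$

**Proposition 6.** *There is $S=S^*\in G+\mathcal P^{-\infty}$ such that $SA+A^*S=0$, $S_0\phi'=0$, and*
$$(S_\tau v,v)\gtrsim\|v-\langle\zeta v\rangle\phi'\|_s^2+\tau^2\|v\|_s^2\qquad(|\tau|\le\tfrac12). \tag{8}$$

*Proof.* We first construct the fibres near a point $(p_0,\tau_0)\in\mathcal K\times[-\frac12,\frac12]$.

*Step 1: all but finitely many eigenvalues.* Enumerate the eigenvalues at $(p_0,\tau_0)$, starting with $0$ if $\tau_0=0$. Let $\Pi_1,\Pi_2,\dots$ be their Riesz projections. We claim that for some $n\ge1$,
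$$(G_{\tau_0}v,v)\ge\gamma\|v\|_s^2\quad\text{whenever }\Pi_1v=\dots=\Pi_nv=0.$$
Otherwise there is a counterexample $v_n$ for each $n$, with $\|v_n\|_s=1$. By (B2), $v_n\rightharpoonup0$ in $H^s$, so $v_n\to0$ in $L^2$. This contradicts (7).

Continue $\Pi_1,\dots,\Pi_n$ to nearby $(p,\tau)$, and put $Q=1-\sum_{l\le n}\Pi_l$. The form $(G_\tau Qv,Qv)+\|(1-Q)v\|_s^2$ is coercive on $H^s$ at $(p_0,\tau_0)$, and hence nearby. So $Q^*G_\tau Q$ controls $\|Qv\|_s^2$. It is conserved, because $Q$ commutes with $A_\tau$.

*Step 2: the remaining eigenvalues.* We attach a smooth conserved form $H_l$ of finite rank to each $\Pi_l$.

In case (S2a), the continued eigenvalue stays imaginary by (B3), and we take $H_l=\Pi_l^*\Pi_l$. In case (S2b), with conserved form $H$, we take $H_l=\pm\Pi_l^*H\Pi_l$. In both cases $H_l$ controls $\|\Pi_lv\|_s^2$.

For $(\lambda,\tau_0)=(0,0)$ we use Lemma 4. By (S1), the eigenvalues of $\mathsf N(p_0,0)$ are real and distinct. By (B3), the spectrum of $\mathsf N(p,\tau)$ is invariant under complex conjugation. So the eigenvalues stay real and distinct nearby, and there is a smooth invertible matrix $\mathsf E$ with $\mathsf E\mathsf N\mathsf E^{-1}$ real and diagonal. Take
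$$(H_lv,v)=|\mathsf E\,q(v)|^2\simeq\tau^2|a_1|^2+|a_2|^2+|a_3|^2.$$
This form is smooth and conserved, and $H_l\phi'=0$ at $\tau=0$.

*Step 3: the local form.* Put $S^{\rm loc}=Q^*G_\tau Q+\sum_lH_l$. It is conserved, and $S^{\rm loc}-G_\tau$ has a smooth kernel.

If $\tau_0\ne0$, the form is coercive on $H^s$, and we choose its neighbourhood to avoid $\tau=0$. If $\tau_0=0$, it annihilates $\phi'$ at $\tau=0$ and controls $\tau^2|a_1|^2+\|v-a_1\Phi_1\|_s^2$. Since $\Phi_1=\phi'+O(\tau)$, this gives (8).

*Step 4: patching.* Conjugation by $e^{i\theta}$ identifies the fibres at $\tau$ and $\tau+1$. Cover $\mathcal K\times\mathbb R/\mathbb Z$ by finitely many of the neighbourhoods above, and average the local forms with a partition of unity in $(p,\tau)$. All the required properties survive convex combinations.

The differences $S_\tau-G_\tau$ are the fibres of the operator with symbol
$$a(\theta,p,k(n+\tau))=e^{-in\theta}(S_\tau-G_\tau)e^{in\theta}\qquad(n\in\mathbb Z).$$
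This symbol decreases rapidly in $n$ with all its derivatives, so the operator is smoothing. ∎

## 5. The wave number as an extra unknown

Let $0<k_*<\min_{\mathcal K}k$. Choose real even functions $\chi,\chi_1\in C_c^\infty(-k_*/2,k_*/2)$, with $\chi=1$ near $0$ and $\chi_1=1$ on $\operatorname{supp}\chi$. We use the same letters for the Fourier multipliers. Define smoothing operators
$$Z\sigma=\phi'(kx)\,\chi_1\sigma,\qquad\Lambda v=\chi\big(\zeta(kx)v\big).$$
The function $\zeta\phi'$ has mean one, and its other harmonics shift frequencies by at least $k$. Hence $\Lambda Z=\chi$.

If a smoothing operator annihilates constants, its symbol vanishes at $\xi=0$. It is then a smoothing operator composed with $\partial_x$. This applies to $SZ$ and to $AZ$, and we write
$$AZ=B\partial_x,\qquad B\in\mathcal P^{-\infty}.$$
By the support condition on $\chi_1$, the operator $Z^*SZ$ is the Fourier multiplier with symbol $\chi_1(\xi)^2\langle\phi'S_{\xi/k}\phi'\rangle$. This symbol is smooth, nonnegative and zero at $\xi=0$. It is therefore $\xi^2$ times a smooth compactly supported function.

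For $\sigma,w\in H^\infty$, set
$$\kappa=\sigma_x,\qquad Y=(\kappa,w),\qquad v=Z\sigma+w,\qquad\eta=\sigma-\Lambda v=(1-\chi)\sigma-\Lambda w.$$
By the preceding remarks, the following quantity depends on $\sigma$ only through $\kappa$:
$$(Sv,v)+\|\eta_x\|^2+\|\chi_1\eta\|^2=(\mathbb SY,Y),\qquad\mathbb S=\operatorname{diag}(1,G)+\mathbb H. \tag{9}$$
Here $\mathbb H=\mathbb H^*$ is a $2\times2$ matrix of smoothing operators.

Let $\mathcal A=A-c\partial_x$ be the linearization in the laboratory frame, and let $B_1=B-cZ$. Define
$$\Gamma'Y=\zeta(B\kappa+Aw)-c\kappa-c\,\partial_x(\zeta w),\qquad\Gamma=\chi\Gamma',$$
$$\mathbb AY=\big(\partial_x\Gamma Y,\ \ \mathcal Aw+B_1\kappa-\phi'\,\Gamma Y\big).$$
These operators preserve real functions, and $\mathbb A-\operatorname{diag}(0,\mathcal A)$ is smoothing. Write $|Y|^2=\|\kappa\|^2+\|w\|_s^2$.

**Proposition 7.** *We have $(\mathbb SY,Y)\simeq|Y|^2$ on $L^2\times H^s$, and*
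$$[\mathbb S,c\partial_x]+\mathbb S\mathbb A+\mathbb A^*\mathbb S=0. \tag{10}$$

*Proof.* Derivatives of $H^\infty$ functions are dense in every Sobolev space. So it suffices to consider $Y=(\sigma_x,w)$ with $\sigma,w\in H^\infty$.

For $|\tau|\le\frac12$, the fibre of $\Lambda$ is $v\mapsto\chi(k\tau)\langle\zeta v\rangle$. By (8) and Parseval's identity for the Bloch transform,
$$\|\partial_x\Lambda v\|^2+\|v-Z\Lambda v\|_s^2\lesssim(Sv,v).$$
Moreover,
$$\kappa=\eta_x+\partial_x\Lambda v,\qquad w=(v-Z\Lambda v)-Z\eta,\qquad\|Z\eta\|_s\lesssim\|\chi_1\eta\|.$$
This proves the lower bound. The upper bound follows from (9).

Identity (10) says that the derivative of (9) in the direction $\dot Y=(\mathbb A+c\partial_x)Y$ vanishes. This direction is
$$\dot\sigma=\Gamma Y+c\kappa,\qquad\dot w=Aw+B_1\kappa-\phi'\Gamma Y.$$
Since $\chi_1\Gamma=\Gamma$, we get
$$\dot v=B\kappa+Aw=Av,\qquad\dot\eta=\dot\sigma-\Lambda Av=c\,\eta_x.$$
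So each of the three terms on the left of (9) has derivative zero. ∎

## 6. Quantization along a modulated phase

Let $\Theta(x,t)$ be a real function such that
$$\Theta_x-k=O(\varepsilon),\qquad\Theta_t+kc=O(\varepsilon), \tag{11}$$
uniformly and with all $x$-derivatives. Here $k$ and $c$ are evaluated at $p(\varepsilon x,\varepsilon t)$. For $\mathsf P\in\mathcal P^\mu$ with symbol $a$, put
$$\mathsf P^\varepsilon=\operatorname{Op}(a^\varepsilon),\qquad a^\varepsilon=a\big(\Theta(x,t),p(\varepsilon x,\varepsilon t),\xi\big).$$
We write $O_\mu(\varepsilon)$ for an operator whose symbol, divided by $\varepsilon$, is bounded in $S^\mu_{1,0}$ uniformly in $\varepsilon$ and $t$.

**Lemma 8.** *Let $\mathsf P\in\mathcal P^\mu$ and $\mathsf Q\in\mathcal P^\nu$.*

*(a) We have $\mathsf P^\varepsilon\mathsf Q^\varepsilon=(\mathsf P\mathsf Q)^\varepsilon+O_{\mu+\nu}(\varepsilon)$ and $(\mathsf P^\varepsilon)^*=(\mathsf P^*)^\varepsilon+O_\mu(\varepsilon)$. For scalar operators, $[\mathsf P^\varepsilon,\mathsf Q^\varepsilon]=[\mathsf P,\mathsf Q]^\varepsilon+O_{\mu+\nu-1}(\varepsilon)$.*

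*(b) We have $\partial_t\mathsf P^\varepsilon=[\mathsf P,c\partial_x]^\varepsilon+O_\mu(\varepsilon)$.*

*(c) If $\mathsf P$ is a matrix of order $0$ with $\mathsf P\ge\gamma$ for all $p\in\mathcal K$, then $\operatorname{Re}(\mathsf P^\varepsilon v,v)\ge(\gamma-C\varepsilon^{1/2})\|v\|^2$.*

*Proof.* Fix $t$ and $x_0$, and let $p_0=p(\varepsilon x_0,\varepsilon t)$. The frozen symbol
$$a^{x_0}=a\big(\Theta(x_0,t)+k_0(x-x_0),p_0,\xi\big)$$
is the symbol of a translate $\mathsf P^{x_0}$ of $\mathsf P$ at $p_0$. Freezing therefore respects products and adjoints exactly. By the first part of (11),
$$|\partial_x^n\partial_\xi^l(a^\varepsilon-a^{x_0})|\le C_{nl}\,\varepsilon\,(1+|x-x_0|)^2(1+|\xi|)^{\mu-l}. \tag{12}$$

(a) The weight $(1+|x-x_0|)^2$ is admissible for the metric of $S_{1,0}$, uniformly in $x_0$. So the composition $\#$ and the adjoint are continuous on the weighted symbol classes, and scalar commutators gain one order there [H, Theorems 18.5.4 and 18.5.10]. Let $b$ be the symbol of $\mathsf Q$. Then
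$$a^\varepsilon\#b^\varepsilon-a^{x_0}\#b^{x_0}=(a^\varepsilon-a^{x_0})\#b^\varepsilon+a^{x_0}\#(b^\varepsilon-b^{x_0})$$
satisfies the bound (12) with order $\mu+\nu$. So does the difference between $a^{x_0}\#b^{x_0}$ and the symbol of $(\mathsf P\mathsf Q)^\varepsilon$. Evaluate these bounds at $x=x_0$, which is arbitrary. This proves the first statement, and the other two follow in the same way.

(b) By (11), $\partial_ta^\varepsilon=(-kc\,\partial_\theta a)^\varepsilon+O(\varepsilon)$ in $S^\mu_{1,0}$. The symbol of $[\mathsf P,c\partial_x]$ is $-kc\,\partial_\theta a$.

(c) Let $R=\varepsilon^{-1/4}$. Take $\beta_l(x)=\beta(x/R-l)$, with $\beta\in C_c^\infty$ real and $\sum_l\beta_l^2=1$. The kernel of $\mathsf P^\varepsilon-\sum\beta_l\mathsf P^\varepsilon\beta_l$ is the kernel of $\mathsf P^\varepsilon$ multiplied by
$$\tfrac12\sum_l(\beta_l(x)-\beta_l(x'))^2=O(R^{-2}|x-x'|^2).$$
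The kernel of $\mathsf P^\varepsilon$ multiplied by $(x-x')^2$ belongs to an operator of order $-2$, so it is $O((1+|x-x'|)^{-2})$. By Schur's test, the difference has norm $O(R^{-2})$.

By (12), replacing $\mathsf P^\varepsilon$ by $\mathsf P^{Rl}$ in $(\mathsf P^\varepsilon\beta_lv,\beta_lv)$ costs $O(\varepsilon R^2)\|\beta_lv\|^2$. Summing over $l$ proves (c). ∎

Applied directly to (10), Lemma 8 would lose derivatives. We avoid this by quantizing $G$ factor by factor. Put
$$W=(A^\varepsilon)^j,\qquad\mathbf G=\varsigma W^*L^\varepsilon W,\qquad\mathbf S=\operatorname{diag}(1,\mathbf G)+\tfrac12\big(\mathbb H^\varepsilon+(\mathbb H^\varepsilon)^*\big).$$
The operators $L^\varepsilon$, $\mathbf G$ and $\mathbf S$ are symmetric, and $\mathbf G=G^\varepsilon+O_{2s}(\varepsilon)$.

**Proposition 9.** *For small $\varepsilon$ we have $(\mathbf SY,Y)\simeq|Y|^2$, and*
$$\big|\big((\partial_t\mathbf S+\mathbf S\mathbb A^\varepsilon+(\mathbb A^\varepsilon)^*\mathbf S)Y,Y\big)\big|\le C\varepsilon|Y|^2. \tag{13}$$

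*Proof.* Let $J=(1+D^2)^{1/2}$. Multiply $\mathbb S$ on both sides by $\operatorname{diag}(1,J^{-s})$ to get an operator of order $0$. The first claim then follows from Proposition 7 and Lemma 8(a),(c).

For the second claim, note that $\mathcal A^\varepsilon=A^\varepsilon-c\partial_x$ and $A^\varepsilon=\partial_xL^\varepsilon+O_0(\varepsilon)$. Also $L^\varepsilon\partial_xL^\varepsilon$ is skew and $c_x=O(\varepsilon)$. Lemma 8(a),(b) gives
$$\partial_tA^\varepsilon+[A^\varepsilon,\mathcal A^\varepsilon]=\partial_tA^\varepsilon-[A^\varepsilon,c\partial_x]=O_{\alpha+1}(\varepsilon),$$
$$\partial_tL^\varepsilon+L^\varepsilon\mathcal A^\varepsilon+(\mathcal A^\varepsilon)^*L^\varepsilon=\partial_tL^\varepsilon-[L^\varepsilon,c\partial_x]+O_\alpha(\varepsilon)=O_\alpha(\varepsilon).$$
By the Leibniz rule, the first line implies $\partial_tW+W\mathcal A^\varepsilon=\mathcal A^\varepsilon W+O_{j(\alpha+1)}(\varepsilon)$. Together with the second line, this yields
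$$\partial_t\mathbf G+\mathbf G\mathcal A^\varepsilon+(\mathcal A^\varepsilon)^*\mathbf G=O_{2s}(\varepsilon).$$

Every other term of the operator in (13) contains a smoothing factor. By Lemma 8, the sum of these terms is the quantization of the corresponding terms of (10), up to $O_{-\infty}(\varepsilon)$. Those terms of (10) sum to zero, because (10) holds and its remaining part $GA+A^*G$ vanishes. ∎

## 7. Proof of Theorem 1

### Step 1. The solution and its phase

Let $u^0$ denote $u^\sigma$ with $\sigma=0$. It is bounded with all its derivatives, and $\operatorname{Res}u^0\in H^\infty$. The difference $u-u^0$ solves a scalar quasilinear equation of first order, plus the skew Fourier multiplier $i\Omega(D)$. The classical energy method [K] gives a unique local solution with $u-u^0$ in $H^\infty$. It continues as long as $\|u-u^0\|_s$ stays bounded.

Let $\mathfrak B$ be the space of real $L^2$ functions with spectrum in $\operatorname{supp}\chi$. On $\mathfrak B$, the $L^2$ norm controls all Sobolev norms and the supremum of every derivative. For $\sigma\in\mathfrak B$, put
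$$\Theta=\varepsilon^{-1}\Psi(\varepsilon x,\varepsilon t)+\sigma,\qquad\kappa=\sigma_x,\qquad w=u-u^\sigma,\qquad Y=(\kappa,w).$$
Define $\sigma$ by
$$\sigma_t=\chi\,(\Gamma')^\varepsilon Y,\qquad\sigma|_{t=0}=0, \tag{14}$$
where the quantization uses this phase $\Theta$. Given $u$, this is a locally Lipschitz differential equation in $\mathfrak B$. So it has a local solution, and $Y$ is $C^1$ in time with values in $H^\infty$.

Since $U_2\in\mathcal D$, we have $|Y(0)|\le\delta+C\varepsilon^{3/2}$. This is less than $\varepsilon$ if $\delta_0$ and $\varepsilon_0$ are small. We work on the maximal subinterval of $[0,T_*/\varepsilon]$, starting at $0$, on which $u$ and $\sigma$ exist and
$$|Y|\le\varepsilon. \tag{15}$$
There the first part of (11) holds, so the symbols $a^\varepsilon$ are uniformly bounded. Then (14) gives $\|\sigma_t\|\lesssim|Y|$, and the second part of (11) follows. Thus Section 6 applies, with constants independent of $\varepsilon$ and $\delta_0$.

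Below, $\phi$ and $\phi'$ without arguments are evaluated at $(\Theta;p(\varepsilon x,\varepsilon t))$. We call a term *negligible* if its $H^s$ norm is at most $C\varepsilon|Y|$.

### Step 2. The residual of $u^\sigma$

Fix $(x,t)$, and compare $u^\sigma$ with $u^h$ for the constant $h=\sigma(x,t)$. We suppress the time variable. Let $d(x,z)=\sigma(x-z)-\sigma(x)$. By (6),
$$\operatorname{Res}u^\sigma=\mathcal R(\Theta,\varepsilon x)+U_\theta\,\big(\sigma_t+f'(u^\sigma)\kappa\big)+\int K'(z)\,d(x,z)\int_0^1U_\theta\big(\Theta(x-z)-r\,d(x,z),\,\varepsilon(x-z)\big)\,dr\,dz .$$

By (11) and (15), the inner integral equals $\phi'(\Theta(x)-kz;p)+\rho(x,z)$, with $k$ and $p$ evaluated at $\varepsilon x$. Each derivative of $\rho$ is bounded by $\varepsilon$ times a polynomial in $|z|$. Also $d=-z\int_0^1\kappa(x-rz)\,dr$, so each derivative of $d$ has $L^2_x$ norm at most $C(1+|z|)\|\kappa\|$. By Minkowski's inequality, the contribution of $\rho$ is negligible.

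For one fixed wave and $\sigma\in\mathfrak B$, we have $B_1\kappa=A(\phi'\sigma)-\sigma A\phi'-c\phi'\kappa$. In the left quantization, $(B_1^\varepsilon\kappa)(x_0)=(B_1^{x_0}\kappa)(x_0)$. Hence
$$B_1^\varepsilon\kappa=-f'(\phi)\phi'\kappa-\int K'(z)\,d(x,z)\,\phi'(\Theta(x)-kz;p)\,dz .$$
Since $U-\phi=O(\varepsilon)$ with all derivatives, we conclude that
$$\operatorname{Res}u^\sigma=\mathcal R(\Theta,\varepsilon x)+\phi'\sigma_t-B_1^\varepsilon\kappa+\text{negligible}. \tag{16}$$
By Proposition 5, $\|\mathcal R(\Theta,\varepsilon x)\|_s\lesssim\varepsilon^{5/2}$. The change of variable $X=\varepsilon x$ costs the factor $\varepsilon^{-1/2}$.

### Step 3. The equation for $Y$

We have
$$w_t=-\partial_x\big(f(u^\sigma+w)-f(u^\sigma)+m(D)w\big)-\operatorname{Res}u^\sigma.$$
Put $b=f'(u^\sigma+w)-f'(\phi)$. The first term on the right equals
$$\mathcal A^\varepsilon w-bw_x-\big[(f'(u^\sigma+w)-f'(u^\sigma))\,u^\sigma_x-kf''(\phi)\phi'w\big].$$
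The bracket is negligible. Indeed, $H^s$ is an algebra, $\|w\|_s\le\varepsilon$, and both $u^\sigma-\phi$ and $u_x^\sigma-k\phi'$ are $O(\varepsilon)$ with all $x$-derivatives.

By Lemma 8, $\chi(\Gamma')^\varepsilon=\Gamma^\varepsilon+O_{-\infty}(\varepsilon)$. Combining these facts with (14) and (16) gives
$$Y_t=\mathbb A^\varepsilon Y-(0,bw_x)+\mathcal F,\qquad|\mathcal F|\le C\big(\varepsilon|Y|+\varepsilon^{5/2}\big). \tag{17}$$

### Step 4. The quasilinear term

We claim that
$$|\operatorname{Re}(\mathbf G(bw_x),w)|\le C\varepsilon\|w\|_s^2. \tag{18}$$
We use the Kato–Ponce and Calderón–Coifman–Meyer estimates [T, §3.6]:
$$\|[J^s,b]h\|\lesssim\|b_x\|_{L^\infty}\|h\|_{s-1}+\|b\|_s\|h\|_{L^\infty},\qquad\|[\mathsf P,b]\|_{L^2\to L^2}\lesssim\|b\|_{W^{1,\infty}}\quad(\mathsf P\in\operatorname{Op}S^1_{1,0}).$$

Split $b$ into $f'(u^\sigma)-f'(\phi)$, which is $O(\varepsilon)$ with all $x$-derivatives, and a remainder which is $O(\varepsilon)$ in $H^s$. The symbolic calculus for the first part and the Kato–Ponce estimate for the second give $\|[J^s,b]w_x\|\lesssim\varepsilon\|w\|_s$. Since $s>3/2$, we also have $\|b\|_{W^{1,\infty}}\lesssim\varepsilon$.

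Let $\mathbf G_0=J^{-s}\mathbf GJ^{-s}$, a symmetric operator of order $0$. Up to $O(\varepsilon)\|w\|_s^2$, the quantity $2\operatorname{Re}(\mathbf G(bw_x),w)$ is the value at $J^sw$ of the quadratic form of
$$\mathbf G_0b\partial_x-\partial_xb\,\mathbf G_0=[\mathbf G_0\partial_x,b]+b[\mathbf G_0,\partial_x]-\mathbf G_0b_x-b_x\mathbf G_0 .$$
Each term on the right has norm $O(\varepsilon)$ on $L^2$. This proves (18).

### Step 5. Conclusion

Let $E=(\mathbf SY,Y)\simeq|Y|^2$. The smoothing part of $\mathbf S$, paired with $bw_x$, contributes $O(\varepsilon)|Y|^2$ to $E'$. So (13), (17) and (18) give
$$E'\le C\varepsilon E+C\varepsilon^{5/2}E^{1/2}.$$
For $t\le T_*/\varepsilon$, Gronwall's lemma yields $|Y(t)|\le C_1(\delta+\varepsilon^{3/2})$, with $C_1$ independent of $\varepsilon$ and $\delta_0$.

Choose $\delta_0$ and $\varepsilon_0^{1/2}$ at most $1/(4C_1)$. Then $|Y|\le\varepsilon/2$, which improves (15). Moreover
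$$\|\sigma(t)\|\le Ct\,(\delta+\varepsilon^{3/2}).$$
So $\sigma$ stays bounded in $\mathfrak B$, and $u-u^0$ stays bounded in $H^s$. Both therefore continue up to time $T_*/\varepsilon$, and (3) holds. Finally,
$$\|\sigma\|_{L^\infty}\le\|\sigma\|^{1/2}\|\sigma_x\|^{1/2}\le C\varepsilon^{-1/2}(\delta+\varepsilon^{3/2}),$$
which gives (4). ∎

## 8. Proof of Theorem 2

Take a real $v_0\in H^\infty$ with $\|v_0\|_s=1$, and let $\delta=\varepsilon^{5/4}$. Let $u$ and $\tilde u$ be the solutions with data $u_{\rm in}$ and $u_{\rm in}+\delta v_0(\cdot-X_0/\varepsilon)$. Put
$$v^\varepsilon=\delta^{-1}(\tilde u-u)(\cdot+X_0/\varepsilon).$$
By (3), $\|v^\varepsilon(t)\|\le C(1+t)$, with $C$ independent of $v_0$ and $\varepsilon$. This function solves
$$v_t^\varepsilon+\partial_x(b^\varepsilon v^\varepsilon+m(D)v^\varepsilon)=0,$$
where $b^\varepsilon$ is the corresponding translate of $\int_0^1f'(u+r(\tilde u-u))\,dr$.

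Pass to a sequence $\varepsilon\to0$ along which $\psi(X_0,0)/\varepsilon\to\theta_0$ in $\mathbb T$. By (4), $b^\varepsilon$ converges boundedly and locally uniformly to $f'(\phi(\theta_0+k(x-ct)))$, with parameters $p(X_0,0)$. So a weak limit of $v^\varepsilon$ solves the linearized equation about this wave, with data $v_0$. Weak $L^2$ solutions of that equation are unique, by duality. Hence
$$\|e^{tA}v_0\|\le C(1+t)\|v_0\|_s\qquad(t\ge0).$$
By linearity this holds for all complex $v_0\in H^\infty$.

Suppose some $A_\tau$ has an eigenvalue with positive real part. Then there is $\gamma>0$ such that $A_\tau$ has an eigenvalue of real part at least $\gamma$, in a fixed bounded set, for all $\tau$ in an interval. Superposing the normalized eigenfunctions gives $v_0\in H^\infty$ with $\|e^{tA}v_0\|\gtrsim e^{\gamma t}$, a contradiction. By (B3), negative real parts are excluded as well. ∎

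## 9. Proof of Theorem 3

### (i) Cnoidal waves

For $u_t+uu_x+u_{xxx}=0$, the cnoidal waves are
$$\phi=M+24k^2\sum_{n\ge1}\frac{n\varrho^n}{1-\varrho^{2n}}\cos n\theta,$$
where $\varrho\in(0,1)$ is the elliptic nome. Each coefficient has positive derivative in $\varrho$. So $(k,M,P)$ are global coordinates, and (H2) holds.

It is classical that $\ker L_0=\operatorname{span}\phi'$. Hence $0$ has multiplicity three [CMP, Proposition 4.1]. Levermore [Lev] proved that the Whitham system of KdV is strictly hyperbolic. This gives (S1).

For (S2), let $H$ be the Hessian at the wave of the higher-order conserved functional of Deconinck and Kapitula [DK]. It is a fourth-order operator that contains one free real parameter. For each value of this parameter, $H$ depends smoothly on $p$ and is conserved. By [BdR, Theorem 1.2], for any given wave the parameter can be chosen so that $H_\tau\gtrsim\tau^2$ for $|\tau|\le\frac12$ and $\ker H_0=\operatorname{span}\phi'$. Thus (S2b) holds for every $(\lambda,\tau)\ne(0,0)$.

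### (ii) Small waves

The argument follows the small-amplitude analyses in [HJ, ARS].

*Zero amplitude.* At $\phi=M$ and $c=f'(M)+m(k)$, the eigenvalues of $A_\tau$ are
$$\lambda_n=i\big(\xi_nm(k)-\Omega(\xi_n)\big),\qquad\xi_n=k(n+\tau).$$
For $n<n'$, we have $\lambda_n=\lambda_{n'}$ exactly when $\Omega'$ has the same mean on $[\xi_n,\xi_{n'}]$ as on $[0,k]$.

The function $\Omega'$ is even and strictly monotone in $|\xi|$; say it is increasing. Its mean on an interval of fixed length increases strictly with the distance of the midpoint from $0$. Its mean on a centred interval increases strictly with the length. So equality occurs only for the intervals $[0,k]$, $[-k,0]$ and $[-k,k]$. All eigenvalues are therefore simple, except for the triple eigenvalue $0$ at $\tau=0$.

Monotonicity also shows that $m$ is strictly monotone on $(0,\infty)$ and that $d_0:=m(0)-\Omega'(k)\ne0$.

*The waves.* Crandall–Rabinowitz bifurcation, among even functions of mean $M$, gives a family that is smooth in $(k,M,a)$:
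$$\phi=M+a\cos\theta+\frac{f''(M)\,a^2}{4(m(k)-m(2k))}\cos2\theta+O(a^3).$$
Changing the sign of $a$ shifts $\theta$ by $\pi$. Hence $c$ and $F$ are smooth functions of $(k,M,e)$, where $e=P-M^2/2=a^2/4+O(a^4)$. The third-order terms of the profile equation give
$$c=f'(M)+m(k)+c_*e+O(e^2),\qquad c_*=\tfrac12\Big(f'''+\frac{f''^2}{m(k)-m(2k)}\Big).$$
Conditions (H2) and (H3) hold for small $a>0$.

*Eigenvalues away from the triple one.* At $a=0$, the form $\varsigma L_\tau$ is coercive in $H^{\alpha/2}$ on the modes $|n|>n_0$, for some $n_0\ge1$. As in Step 1 of Proposition 6, it stays coercive on the continued invariant subspace. So all eigenvalues belonging to that subspace satisfy (S2b). The finitely many other simple eigenvalues stay simple, and they stay imaginary by (B3).

By compactness in $\tau$, it remains to treat the three eigenvalues near $0$, for $(a,\tau)$ near $(0,0)$.

*The triple eigenvalue.* For $a\ne0$ and $\tau=0$, all three eigenvalues vanish by (5). So the multiplicity is exactly three, and Lemma 4 applies.

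Consider the monic cubic whose roots are the three numbers $\lambda/(ik\tau)$. The $l$-th elementary symmetric function of the three eigenvalues is smooth in $(k,M,a,\tau)$. By Lemma 4 it vanishes to order $l$ at $\tau=0$ when $a\ne0$, and hence also when $a=0$. So the cubic has smooth coefficients. They are real by (B3), even in $a$ by the shift of $\theta$, and even in $\tau$ because $A$ is real.

Let $\Delta$ be the discriminant of the cubic. At $a=0$, the formula for $\lambda_n$ gives
$$\Delta=d_0^4\,k^2\Omega''(k)^2\tau^2+O(\tau^4).$$

At $\tau=0$, Lemma 4 shows that $\Delta$ is the discriminant of the characteristic polynomial of $F'(p)$. Write (2) in the variables $(k,M,e)$, and subtract $f'(M)+\Omega'(k)$ from its coefficient matrix. The result is
$$\begin{pmatrix}O(e)&kf''+O(e)&kc_*+O(e)\\O(e^2)&d_0+O(e)&f''+O(e)\\\Omega''e+O(e^2)&O(e)&O(e)\end{pmatrix}.$$
Its trace is $d_0+O(e)$, and its second invariant is $O(e)$. Its determinant is
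$$k\Omega''e\,(f''^2-c_*d_0)+O(e^2)=-\tfrac12kd_0Ie+O(e^2).$$
Therefore $\Delta=2kd_0^4Ie+O(e^2)$ at $\tau=0$. By evenness,
$$\Delta=d_0^4\big(k^2\Omega''(k)^2\tau^2+2kIe\big)+O\big((\tau^2+e)^2\big).$$

If $I>0$, this is positive for all small $(a,\tau)\ne(0,0)$, so the three roots are real and distinct. At $\tau=0$ this is (S1). For $\tau\ne0$ it is (S2a). ∎
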